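\documentclass[a4paper]{amsart}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{reminder}[theorem]{Reminder}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
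\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Isoperimetric weights and Lipschitz comparison for the volumes of balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the universal cover of every Riemannian $n$-torus, and of every enlargeable manifold, contains at each scale a point whose Gaussian-weighted volume is at least the Euclidean one. This sharp inequality is an averaged form of Gromov's generalized Geroch conjecture. For balls of a single radius we obtain the conjecture up to a factor $2$ in the radius. This gives the systolic inequality for these manifolds with a constant of the optimal order $\sqrt n$.

We also prove Llarull's inequality, with its sharp constant, under a hypothesis on the volumes of small balls only. It holds for bounded measurable metrics on oriented pseudomanifolds, with no spin condition and no restriction on the singularities.

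All results come from a weight, constructed by Brouwer's theorem, for which the Euclidean isoperimetric and logarithmic Sobolev inequalities hold up to an explicit potential. Neither Dirac operators nor minimal hypersurfaces are used.
\end{abstract}

\keywords{Macroscopic scalar curvature, Lipschitz maps, singular spaces, systolic inequality, logarithmic Sobolev inequality, optimal transport}
\subjclass[2020]{Primary: 53C23, 53C21; Secondary: 49Q22, 51F30}

\maketitle
\tableofcontents

\section{Introduction and summary}

How much of scalar curvature comparison can be stated, and proved, in terms of distances and volumes alone? On a smooth Riemannian $n$-manifold one has
\begin{equation}\label{eq:expansion}
 \vol B(y,r)=\omega_nr^n\Big(1-\frac{\scal(y)}{6(n+2)}\,r^2+O(r^4)\Big),
\end{equation}
where $\omega_n$ is the volume of the Euclidean unit ball. So a lower bound on scalar curvature is an upper bound on the volumes of small balls. In this form it makes sense without any smoothness, and also at scales that are not small. Our model for a comparison theorem is the following, where $\SSS^n$ denotes the unit sphere.

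\begin{theorem}[\cite{Lla}]\label{thm:Llarull}
Let $M$ be a closed connected smooth Riemannian spin manifold of dimension $n\ge2$ with $\scal\ge n(n-1)$. Then every smooth $1$-Lipschitz map $M\to\SSS^n$ of non-zero degree is an isometry.
\end{theorem}

This has been extended to Lipschitz maps and to metrics of low regularity by Cecchini, Hanke and Schick \cite{CHS} and by Lee and Tam \cite{LT}; see also B\"ar \cite{Baer}. Cecchini, Hanke, Schick and Sch\"onlinner \cite{CHSS}, whose paper is our starting point, and Sch\"onlinner \cite{Sch} allowed cone-like singularities. Wang, Wang, Xie and Zhu \cite{WWXZ} removed the spin condition in the smooth case. In these results the curvature hypothesis is imposed on a smooth part of the space, in the sense of distributions, or on approximating smooth metrics. Gromov \cite[Section 26]{Gro101} proposed to use the volumes of balls instead; see \cite{Deng,WW} for work on this notion.

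At a fixed scale, the basic problem is already present for tori. Their metrics cannot have positive scalar curvature \cite{SY,GL}, and the following is expected to be the reason.

\begin{conjecture}[Generalized Geroch conjecture \cite{GroLarge,GuthICM}]\label{conj}
For every Riemannian metric on $T^n$ and every $R>0$, the universal cover contains a ball of radius $R$ and volume at least $\omega_nR^n$.
\end{conjecture}

Burago and Ivanov \cite{BI} proved the asymptotic statement for $R\to\infty$. Guth \cite{GuthBalls} proved the inequality for all $R$ and all aspherical manifolds, with a small dimensional constant in place of $\omega_n$. We obtain the sharp constant at every scale after averaging over the radius. Our setting is as follows.

\begin{reminder}\label{rem:spaces}
An \emph{oriented pseudomanifold} of dimension $n$ is, for us, a locally finite simplicial complex $X$ which is a union of $n$-simplices, oriented so that their sum is a cycle. Proper maps $X\to\R^n$, and maps $X\to\SSS^n$ which are constant outside a compact set, then have a degree. We always assume $n\ge2$.

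We call $X$ \emph{Riemannian} if each $n$-simplex carries a measurable Riemannian metric which is bounded above and below by Euclidean ones. No compatibility along the faces is required. A function is \emph{locally Lipschitz} if it is continuous and Lipschitz on each simplex. For connected $X$ we put
\[
 d(x,y):=\sup\{\varphi(x)-\varphi(y)\mid \varphi\text{ locally Lipschitz},\ |d\varphi|\le1\text{ a.e.}\}.
\]
The class of functions in this formula is closed under maxima, minima and locally uniform limits. Hence it contains $d(\cdot,y)$, and it contains every function that is $1$-Lipschitz for $d$.

Oriented smooth manifolds with continuous metrics are examples, and for them $d$ is the path metric. The metric completions of oriented manifolds with cone-like singularities in the sense of \cite{CHSS} are further examples.
\end{reminder}

Define the \emph{Gaussian volume} at $y\in X$ and at the scale $\tau>0$ by
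\[
 \G(y,\tau):=(4\pi\tau)^{-n/2}\int_Xe^{-d(x,y)^2/4\tau}\,d\!\vol(x).
\]
This is the mean of $\vol B(y,r)/\omega_nr^n$ with respect to a probability density in $r$ that is concentrated around $\sqrt{2n\tau}$. It equals $1$ on $\R^n$. Let $\SSS^n_\varrho$ be the round sphere of radius $\varrho$.

\begin{theorem}\label{thm:main}
Let $X$ be a connected oriented Riemannian pseudomanifold of dimension $n$. Let $f\colon X\to\SSS^n_\varrho$ be a $1$-Lipschitz map which is constant outside a compact set and has non-zero degree. Then, for all $\tau>0$ and $R>0$,
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{main:a} $\displaystyle\sup_{y\in X}\G(y,\tau)\ge\exp\Big(-\frac{n^2\tau}{3\varrho^2}\Big)$,
\item\label{main:b} $\displaystyle\sup_{y\in X}\vol B(y,R)\ge\omega_n\varrho^n\big(1-e^{-R/2\varrho}\big)^n$.
\end{enumerate}
\end{theorem}

We call a closed connected manifold \emph{enlargeable} if, for some and hence every Riemannian metric and for every $\varrho$, it has a connected oriented cover which admits a map $f$ as in Theorem \ref{thm:main}. This is the notion of \cite{GL} without the spin condition. Closed manifolds of non-positive sectional curvature are enlargeable, and so are closed oriented manifolds that map to $T^n$ with non-zero degree.

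\begin{corollary}\label{cor:Geroch}
Let $M$ be an enlargeable $n$-manifold with a continuous Riemannian metric. Then on the universal cover $\widetilde M$ we have, for all $\tau>0$ and $R>0$,
\[
 \max_{y\in\widetilde M}\G(y,\tau)\ge1,\qquad \sup_{y\in\widetilde M}\vol B(y,R)\ge\omega_n(R/2)^n .
\]
\end{corollary}

Flat tori give equality in the first inequality for every $\tau$. For smooth metrics we have $\G(y,\tau)=1-\frac13\scal(y)\tau+O(\tau^2)$. So the limit $\tau\to0$ is a new proof, in all dimensions, that enlargeable manifolds carry no metric of positive scalar curvature. For tori, the limit $\tau\to\infty$ is the inequality of Burago and Ivanov.

The second inequality has a consequence for the systole, that is, the length of the shortest non-contractible loop.

\begin{corollary}\label{cor:systole}
Every enlargeable Riemannian $n$-manifold satisfies
\[
 \sys(M)\le4\,\omega_n^{-1/n}\vol(M)^{1/n}\le2\sqrt n\,\vol(M)^{1/n}.
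\]
\end{corollary}

Inequalities of this form go back to Gromov \cite{GroFill}. The best earlier constants that we know of are linear in $n$. They are due to Guth \cite{GuthSys} for tori and to Nabutovsky \cite{Nab} for all essential manifolds. By the Minkowski--Hlawka theorem there are flat tori with $\sys\ge\omega_n^{-1/n}\vol^{1/n}$. Hence the first constant in Corollary \ref{cor:systole} is within a factor $4$ of the optimal one in every dimension.

As $\tau\to0$, Theorem \ref{thm:main} \ref{main:a} gives Llarull's inequality with $n^2$ in place of $n(n-1)$. Applying our method to a cone over the space yields the sharp constant.

\begin{theorem}\label{thm:metricLlarull}
Let $M$ be a compact connected oriented Riemannian pseudomanifold of dimension $n\ge2$ which admits a $1$-Lipschitz map $f\colon M\to\SSS^n$ of non-zero degree. Let $\kappa\in\R$ and $r_0>0$, and assume that
\[
 \vol B(y,r)\le\omega_nr^n\Big(1-\frac{\kappa}{6(n+2)}\,r^2\Big)\qquad\text{for all }y\in M\text{ and }0<r\le r_0.
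\]
Then $\kappa\le n(n-1)$.
\end{theorem}

Here the metric need not be continuous anywhere, and $M$ need not be a manifold. For smooth $M$ we recover the inequality $\min\scal\le n(n-1)$ of \cite{WWXZ}.

We point out what is not proved here. Conjecture \ref{conj} itself remains open, because of the factor $2$ in Corollary \ref{cor:Geroch}; Remark \ref{rem:two} locates this loss. We also do not discuss the cases of equality, or maps that are only area non-increasing.

The argument has two parts.
\begin{enumerate}[label=$\triangleright$]
\item In Section \ref{sec:weights} we start from a proper map $F\colon X\to\R^n$ of non-zero degree and solve a regularized form of the system
\[
 -\operatorname{div}(w\,e)=wF,\qquad w=\mathrm{const}\cdot\chi(u)\,|\det du|,
\]
for a map $u\colon X\to\R^n$. Here $e$ is the isometric factor in the polar decomposition of $du$, and $\chi$ is a cutoff function. The solution comes from Brouwer's theorem, and the degree prevents $w$ from vanishing. Testing the system with an optimal transport map composed with $u$ gives Euclidean inequalities for the weight $w$, see Theorem \ref{thm:weights}.
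\item In Section \ref{sec:volumes} we apply these inequalities to entropy-maximizing couplings of $w$ with itself and integrate over the scale. This proves Theorem \ref{thm:main}. In Section \ref{sec:Llarull} we keep track of one further term and prove Theorem \ref{thm:metricLlarull}.
\end{enumerate}

Several ingredients are borrowed. The transport proofs of the isoperimetric and logarithmic Sobolev inequalities are due to Gromov \cite{GroIso} and Cordero-Erausquin \cite{CE}. Serre \cite{Serre} combined transport maps with divergence-free positive symmetric tensors, and our system produces such a tensor, up to the force $F$, in the coordinates $u$. The potential in Definition \ref{def:weight} is familiar from Callias operators, see \cite{CZ}, and the use of an auxiliary measure follows Perelman \cite{Per}. The integration over the scale is modelled on Bobkov, Gentil and Ledoux \cite{BGL}.

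\section{Isoperimetric weights}\label{sec:weights}

\subsection{Definition, existence theorem}

Let $X$ be an oriented Riemannian pseudomanifold of dimension $n$. It need not be connected or complete. Integrals are taken with respect to $\vol$ unless another measure is indicated. For a probability density $\rho$ on $X$ we write $H(\rho):=-\int\rho\log\rho$.

For a linear map $L\colon T_xX\to\R^n$ we denote by $|L|$ its Hilbert--Schmidt norm, and by $|L|_1$ and $|\det L|$ the sum and the product of its singular values. If $L$ is invertible, then $L=Ae$ with $A$ symmetric and positive definite and with $e=e(L)$ a linear isometry. The map $L\mapsto|\det L|\,e(L)$ extends continuously by zero to all $L$. For every $L'$ and every symmetric positive semidefinite matrix $C$ we have
\begin{equation}\label{eq:AMGM}
 \langle e(L),L'\rangle\le|L'|_1,\qquad \langle e(L),CL\rangle=\tr(CA)\ge n\big(\det C\,|\det L|\big)^{1/n}.
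\end{equation}

\begin{definition}\label{def:weight}
Let $F\colon X\to\R^n$ be locally Lipschitz and put $P_F:=2|dF|_1-|F|^2$. An \emph{isoperimetric weight} for $F$ is a probability density $w\in L^{1+1/n}_{\mathrm{loc}}(X)$ with the following properties. For every compactly supported Lipschitz function $\psi$ with $\int\psi^2w=1$ and every $\tau>0$,
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item\label{W1} $\displaystyle n\,\omega_n^{1/n}\,e^{-H(\psi^2w)/n}\le\int\big(|d(\psi^2)|+\psi^2|F|\big)w$,
\item\label{W2} $\displaystyle H(\psi^2w)+\tau\int\big(4|d\psi|^2+P_F\psi^2\big)w\ge n+\frac n2\log(4\pi\tau)$.
\end{enumerate}
\end{definition}

For example, the standard Gaussian density is an isoperimetric weight for the identity map of $\R^n$. In this case \ref{W2} is the sharp Euclidean logarithmic Sobolev inequality.

\begin{theorem}\label{thm:weights}
Let $F\colon X\to\R^n$ be a proper locally Lipschitz map of non-zero degree. Assume that $P_F\le K$ almost everywhere for some constant $K$. Then there is an isoperimetric weight $w$ for $F$ with $\int|F|^2w\le K$.
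\end{theorem}

The rest of this section contains the proof. The map $F$ has non-zero degree on some component of $X$, and this component is non-compact. We may therefore assume that $X$ is connected and non-compact.

\subsection{A finite-dimensional equation}

\begin{setup}\label{setup:discrete}
Put $p:=n+1$, so that the dual exponent is $p'=p/n=1+1/n$. Fix an integer $j\ge1$. Let
\begin{enumerate}[label=$\triangleright$]
\item $\Omega\subset X$ be a finite union of $n$-simplices whose interior contains $\{|F|\le j+2\}$, with frontier $\partial\Omega$ in $X$;
\item $\chi\colon\R^n\to[0,1]$ be continuous, not identically zero, and supported in $\{|z|\le1/j\}$;
\item $I_l$ be piecewise affine interpolation on the $l$-th subdivision of $\Omega$ from Appendix \ref{app}, and $F_l:=I_lF$;
\item $V_l$ be the finite-dimensional space of continuous maps $\Omega\to\R^n$ which are affine on the simplices of this subdivision and vanish on $\partial\Omega$.
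\end{enumerate}
We only consider $l$ so large that $|F_l-F|\le1$ on $\Omega$.
\end{setup}

Let $u\in F_l+V_l$. On $\partial\Omega$ the affine homotopy from $u$ to $F$ avoids the closed unit ball. Since $\deg F\ne0$, the image of $u$ contains this ball. By the area formula,
\[
 J(u):=\int_\Omega\chi(u)\,|\det du|\ \ge\ \int_{\R^n}\chi\ >\ 0 .
\]
This is the only use of the degree in the construction. For $0<\delta\le1$ we define
\[
 w(u):=\frac{\chi(u)\,|\det du|}{J(u)},\qquad \sigma(u):=w(u)\,e(du)+\delta\,|du|^{p-2}du .
\]
Then $w(u)$ is a probability density on $\Omega$, and $|u|\le1/j$ wherever $w(u)>0$.

\begin{lemma}\label{lem:discrete}
There are $\delta\in(0,1]$ and maps $u_l\in F_l+V_l$, bounded in $W^{1,p}(\Omega)$, such that $w_l:=w(u_l)$ and $\sigma_l:=\sigma(u_l)$ satisfy
\begin{gather}
 \int\langle\sigma_l,d\zeta\rangle=\int w_l\,F\cdot\zeta\qquad\text{for all }\zeta\in V_l,\label{eq:system}\\
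 \delta\int|du_l|^{p-1}\le\frac1j,\qquad \int w_l\Big(F\cdot F_l-|dF_l|_1-\frac{|F|}j\Big)\le\frac1j.\label{eq:small}
\end{gather}
\end{lemma}

\begin{proof}
For $v\in V_l$ put $u=F_l+v$ and define $\mathcal A(v)\in V_l^*$ by
\[
 \mathcal A(v)\zeta:=\int\langle\sigma(u),d\zeta\rangle-\int w(u)\,F\cdot\zeta .
\]
The map $\mathcal A\colon V_l\to V_l^*$ is continuous by dominated convergence. By \eqref{eq:AMGM} and the convexity of $|\cdot|^p$,
\begin{equation}\label{eq:coercive}
 \mathcal A(v)v\ge\frac\delta p\big(\|du\|_p^p-\|dF_l\|_p^p\big)+\int w(u)\Big(F\cdot F_l-|dF_l|_1-\frac{|F|}j\Big).
\end{equation}
By Lemma \ref{lem:app}, $F_l$ and $dF_l$ are bounded uniformly in $l$, and $\|dv\|_p$ is a norm on $V_l$. So the last integral is bounded independently of $v$, $l$ and $\delta$, and $\mathcal A(v)v>0$ on a large sphere in $V_l$. By Brouwer's theorem, in the form of \cite[Section 9.1]{Evans}, $\mathcal A$ has a zero $v_l$. Then $u_l:=F_l+v_l$ solves \eqref{eq:system}.

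By \eqref{eq:coercive} we have $\delta\|du_l\|_p^p\le C$, with $C$ independent of $l$ and $\delta$. H\"older's inequality gives $\delta\int|du_l|^{p-1}\le C'\delta^{1/p}$. We fix $\delta$ so small that $C'\delta^{1/p}\le1/j$ and $\delta\|dF_l\|_p^p\le1/j$ for all $l$. Then \eqref{eq:small} follows, its second part from \eqref{eq:coercive}. For this $\delta$, the maps $u_l$ are bounded in $W^{1,p}(\Omega)$ by Lemma \ref{lem:app} \ref{app:Morrey}.
\end{proof}

In particular, $w_l$ and $\sigma_l$ are bounded in $L^{p'}(\Omega)$. After passing to a subsequence we have
\[
 u_l\to u\ \text{ uniformly and weakly in }W^{1,p},\qquad J(u_l)\to J\in(0,\infty),\qquad w_l\rightharpoonup w^j\ \text{ in }L^{p'}.
\]
The limit $w^j$ is a probability density, which we extend by zero to $X$. Since $dF_l\to dF$ in $L^p$ and $2|dF|_1\le K+|F|^2$, the second inequality in \eqref{eq:small} gives
\begin{equation}\label{eq:moment}
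 \int|F|^2w^j\le K+\frac2j\Big(1+\int|F|\,w^j\Big).
\end{equation}
We do not need $u$ to solve any equation. The estimates will be made for $u_l$.

\subsection{The transport estimate}

We stay in Setup \ref{setup:discrete}. Let $\psi$ be a Lipschitz function with compact support in the interior of $\Omega$, put $\varphi:=\psi^2$, and assume that $\int\varphi w^j\le1$. We denote by $\bar B_R\subset\R^n$ the closed ball of radius $R$ around $0$.

\begin{lemma}\label{lem:transport}
Let $U\colon\bar B_R\to\R$ be continuous and convex with $\int e^{-U}=1$, and let $0<\eps<1$. There is a smooth map $T\colon\R^n\to\bar B_R$, with $DT$ symmetric and positive semidefinite, such that for all large $l$
\[
 \det DT(u_l)\,|\det du_l|\ge(1-\eps)\,\varphi\,w_l\,e^{U(T(u_l))}\qquad\text{a.e.\ on }\Omega .
\]
\end{lemma}

\begin{proof}
Put $\theta_l:=\varphi\chi(u_l)/J(u_l)$, so that $\varphi w_l=\theta_l|\det du_l|$. These functions converge uniformly to $\theta:=\varphi\chi(u)/J$. Let $k(z)$ be the maximum of $\theta$ on $u^{-1}(z)$, and $k(z):=0$ if this set is empty. Then $k$ is upper semicontinuous with compact support.

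Since $p>n$, the area formula holds for $u$ by \cite{MM}, and $\det du_l\rightharpoonup\det du$ on each simplex by \cite[Section 8.2.4]{Evans}. Therefore
\[
 \int_{\R^n}k\le\int\theta\,|\det du|\le\liminf_l\int\theta_l\,|\det du_l|=\int\varphi w^j\le1 .
\]
For $0<r<1$ let $k_r(z):=\max_{|z'-z|\le2r}k(z')+r\,\mathbf 1_{\bar B_2}(z)$. As $r\to0$ this decreases to $k$, so we can fix $r$ with $\int k_r\le(1-\eps)^{-1}$.

By Brenier \cite{Bre} and McCann \cite[Theorem 4.4]{McC}, there is a convex function $\Lambda$ on $\R^n$ with $\nabla\Lambda\in\bar B_R$ whose almost everywhere defined Hessian satisfies
\[
 \det\nabla^2\Lambda=\frac{k_r}{\int k_r}\,e^{U(\nabla\Lambda)}\qquad\text{a.e.\ on }\{k_r>0\}.
\]
Let $T:=\vartheta*\nabla\Lambda$, where $\vartheta$ is a smooth probability density supported in $\bar B_r$. The singular part of the distributional Hessian of $\Lambda$ is non-negative, so $DT\ge\vartheta*\nabla^2\Lambda$. The function $\log\det$ is concave and $U$ is convex. Hence Jensen's inequality gives, for $|z|\le1$,
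\[
 \det DT(z)\ge(1-\eps)\,e^{U(T(z))}\inf_{|z'-z|\le r}k_r(z').
\]
Let $l$ be so large that $|u_l-u|\le r$ and $|\theta_l-\theta|\le r$. If $w_l(x)>0$, then $z=u_l(x)$ satisfies $|z|\le1$, and the infimum is at least $k(u(x))+r\ge\theta_l(x)$. If $w_l(x)=0$, there is nothing to prove.
\end{proof}

\begin{proposition}\label{prop:approx}
Put $\rho:=\varphi w^j$. For $\tau,R>0$ let $Z_R:=\int_{\bar B_R}e^{-|z|^2/4\tau}dz$. Then
\begin{gather}
 n\,\omega_n^{1/n}\int\rho^{1+1/n}\le\int\big(|d\varphi|+\varphi|F|\big)w^j+\frac{\|d\varphi\|_\infty}j,\label{eq:approx1}\\
 \int\rho\,(\log\rho+n+\log Z_R)\le\tau\int\big(4|d\psi|^2+P_F\varphi\big)w^j+\frac{R\|d\varphi\|_\infty+2\tau\|d(\varphi F)\|_\infty}j.\label{eq:approx2}
\end{gather}
\end{proposition}

\begin{proof}
Let $T$ be as in Lemma \ref{lem:transport}. Write $T_l:=T(u_l)$, $e_l:=e(du_l)$ and $\rho_l:=\varphi w_l$. We insert $\zeta=I_l(\varphi T_l)\in V_l$ into \eqref{eq:system}. By Lemma \ref{lem:app} \ref{app:nonlinear}, and because $\sigma_l$ and $w_l$ are bounded in $L^{p'}$, we may omit $I_l$ at the cost of an error $o(1)$ as $l\to\infty$. Thus
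\[
 \int\big\langle\sigma_l,\ T_l\otimes d\varphi+\varphi\,DT(u_l)\,du_l\big\rangle=\int\rho_l\,F\cdot T_l+o(1).
\]
We have $\langle du_l,DT(u_l)du_l\rangle\ge0$. So, by \eqref{eq:small}, the term $\delta|du_l|^{p-2}du_l$ contributes at least $-R\|d\varphi\|_\infty/j$ to the left hand side. To the term $w_le_l$ we apply \eqref{eq:AMGM} and Lemma \ref{lem:transport}. This gives
\begin{equation}\label{eq:master}
 n\int\rho_l\Big((1-\eps)\rho_l\,e^{U(T_l)}\Big)^{1/n}\le\int w_l\,T_l\cdot\big(\varphi F-e_l\nabla\varphi\big)+\frac{R\|d\varphi\|_\infty}j+o(1).
\end{equation}

First take $R=1$ and $U=\log\omega_n$. Letting $l\to\infty$ and then $\eps\to0$, we obtain \eqref{eq:approx1} from the weak lower semicontinuity of the $L^{p'}$-norm.

Next take $U(z)=|z|^2/4\tau+\log Z_R$, and apply $ns^{1/n}\ge n+\log s$ on the left hand side of \eqref{eq:master}. Since $\nabla\varphi=2\psi\nabla\psi$ and $e_l$ is an isometry,
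\[
 T_l\cdot(\varphi F-e_l\nabla\varphi)-\frac{\varphi|T_l|^2}{4\tau}\le\tau\,|\psi F-2e_l\nabla\psi|^2=\tau\big(4|d\psi|^2+\varphi|F|^2-2F\cdot e_l\nabla\varphi\big).
\]
To estimate the last term we insert $\zeta=I_l(\varphi F)$ into \eqref{eq:system}. By Lemma \ref{lem:app} \ref{app:linear}, \eqref{eq:AMGM} and \eqref{eq:small},
\[
 -\int w_l\,F\cdot e_l\nabla\varphi\le\int\rho_l\big(|dF|_1-|F|^2\big)+\frac{\|d(\varphi F)\|_\infty}j+o(1).
\]
Together, these estimates give \eqref{eq:approx2} with $w_l$ in place of $w^j$ and $(1-\eps)Z_R$ in place of $Z_R$, up to an error $o(1)$. The functional $\int\rho\log\rho$ is convex and continuous on the non-negative functions in $L^{p'}(\Omega)$, hence weakly lower semicontinuous. Letting $l\to\infty$ and $\eps\to0$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weights}}

We let $j\to\infty$. Every compact set lies in the interior of $\Omega$ for large $j$. Applying \eqref{eq:approx1} to cutoff functions $0\le\psi\le1$, we see that $(w^j)$ is bounded in $L^{p'}$ on each compact set. So a subsequence converges weakly in $L^{p'}_{\mathrm{loc}}$ to some $w\ge0$.

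By \eqref{eq:moment} we have $\limsup_j\int|F|^2w^j\le K$. Since $F$ is proper, no mass escapes to infinity. Hence $\int w=1$ and $\int|F|^2w\le K$.

Let $\psi$ be a compactly supported Lipschitz function with $\int\psi^2w<1$. Then Proposition \ref{prop:approx} applies for all large $j$ in our subsequence. By lower semicontinuity, \eqref{eq:approx1} and \eqref{eq:approx2} hold for $w$, without the error terms. Replacing $\psi$ by $s\psi$ with $s\uparrow1$ extends this to the case $\int\psi^2w=1$.

Now \ref{W1} follows from Jensen's inequality $\int\rho^{1+1/n}\ge e^{-H(\rho)/n}$. Property \ref{W2} follows because $Z_R\to(4\pi\tau)^{n/2}$ as $R\to\infty$. \qed

\section{From weights to volumes}\label{sec:volumes}

\subsection{Entropic couplings}

We have no pointwise control of $w$, and it must not appear in the final result. For this reason we apply \ref{W1} and \ref{W2} to families of densities whose average is fixed.

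\begin{setup}\label{setup:coupling}
Let $X$, $F$, $K$ and $w$ be as in Theorem \ref{thm:weights}. Let
\begin{enumerate}[label=$\triangleright$]
\item $D\colon X\times X\to[0,\infty)$ be continuous and zero on the diagonal, such that each $D(\cdot,y)$ is locally Lipschitz with $|d_xD|\le1$ almost everywhere;
\item $\psi_A$ be the positive multiple of $\min\{1,(2-|F|/A)_+\}$ with $\int\psi_A^2w=1$, where $A$ is large;
\item $S:=\supp\psi_A$, \ $m:=\psi_A^2w\cdot\vol$, \ $H_m:=H(\psi_A^2w)$ \ and \ $\eta:=4\int|d\psi_A|^2w$.
\end{enumerate}
\end{setup}

The set $S$ is compact and $H_m$ is finite. For large $A$, the bound $2|dF|_1\le K+|F|^2$ gives $|d\psi_A|^2\le C|F|^2\,\mathbf 1_{\{|F|\ge A\}}$. Hence
\begin{equation}\label{eq:cutoff}
 \eta\to0,\qquad\psi_A\to1\ \text{pointwise},\qquad\limsup\int|F|\,dm\le\sqrt K\qquad\text{as }A\to\infty .
\end{equation}

By a \emph{coupling} we mean a probability measure $\pi=q\cdot m\otimes m$ on $S\times S$ whose two marginals are equal to $m$. We put $\Ent(\pi):=\int\log q\,d\pi$. For a continuous function $c$ on $S\times S$ let
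\[
 \Phi(c):=\sup_\pi\Big(H_m-\Ent(\pi)-\int c\,d\pi\Big).
\]
If $\Ent(\pi)<\infty$, then $\rho_y:=q(\cdot,y)\psi_A^2w$ is a probability density for almost all $y$, and
\begin{equation}\label{eq:conditional}
 \int H(\rho_y)\,dm(y)=H_m-\Ent(\pi).
\end{equation}
Applying Jensen's inequality to each $\rho_y$, we obtain
\begin{equation}\label{eq:Gibbs}
 \Phi(c)\le\int\log\Big(\int_Se^{-c(x,y)}\,d\!\vol(x)\Big)\,dm(y).
\end{equation}

We also need a crude lower bound. For $0<r\le1$ we can partition $S$ into at most $Cr^{-n}$ Borel sets $S_i$ with $D\le r$ on $S_i\times S_i$. The coupling $\pi^r:=\sum m|_{S_i}\otimes m|_{S_i}/m(S_i)$, summed over the sets of positive measure, satisfies
\begin{equation}\label{eq:blocks}
 D\le r\quad\pi^r\text{-a.e.},\qquad \Ent(\pi^r)=-\sum m(S_i)\log m(S_i)\le\log(Cr^{-n}).
\end{equation}

From now on let $c=\gamma\circ D$ with $\gamma$ locally Lipschitz. Since $c$ is bounded on $S\times S$, the supremum $\Phi(c)$ is attained at a unique coupling $\pi$. Its density has the form
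\[
 q(x,y)=\exp\big(a_1(x)+a_2(y)-c(x,y)\big)
\]
with bounded measurable functions $a_1$ and $a_2$. This is the solvability of the Schr\"odinger system, see \cite[Section 2]{DMG}. The condition on the first marginal reads
\[
 a_1(x)=-\log\int e^{a_2(y)-c(x,y)}\,dm(y),
\]
and we use this formula to define $a_1$ on all of $X$. Then $q(\cdot,y)$ is positive and locally Lipschitz, however irregular $m$ may be, and
\begin{equation}\label{eq:score}
 d_x\log q=\alpha-d_xc,\qquad\text{where}\quad\alpha(x):=\int d_xc(x,y)\,q(x,y)\,dm(y).
\end{equation}

\begin{lemma}\label{lem:averaged}
With $h:=\Phi(c)+\int c\,d\pi$ we have, for all $\tau>0$,
\begin{gather}
 n\,\omega_n^{1/n}e^{-h/n}\le2\int|d_xc|\,d\pi+\int|F|\,dm+\sqrt\eta,\label{eq:av1}\\
 h+\tau\Big(\int|d_xc|^2\,d\pi-\int|\alpha|^2\,dm+\int P_F\,dm+\eta\Big)\ge n+\frac n2\log(4\pi\tau).\label{eq:av2}
\end{gather}
\end{lemma}

\begin{proof}
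We apply \ref{W1} and \ref{W2} to $\psi_y:=\psi_A\sqrt{q(\cdot,y)}$ and integrate over $y$ with respect to $m$. By \eqref{eq:conditional}, the mean of $H(\psi_y^2w)$ is $h$. By \eqref{eq:score} and the Cauchy--Schwarz inequality,
\[
 \iint|d(\psi_y^2)|\,w\,d\!\vol\,dm(y)\le\int|d(\psi_A^2)|\,w+\int|\alpha-d_xc|\,d\pi\le\sqrt\eta+2\int|d_xc|\,d\pi .
\]
Together with Jensen's inequality, this proves \eqref{eq:av1}.

Next, $4|d\psi_y|^2=q\,|2d\psi_A+\psi_A(\alpha-d_xc)|^2$. For fixed $x$, the form $\alpha-d_xc$ has mean zero with respect to the probability measure $q(x,\cdot)\,m$. Hence
\[
 \iint4|d\psi_y|^2\,w\,d\!\vol\,dm(y)=\eta+\int|d_xc|^2\,d\pi-\int|\alpha|^2\,dm,
\]
which proves \eqref{eq:av2}.
\end{proof}

For $\tau>0$ let $c_\tau:=D^2/4\tau$. We write $\pi_\tau$ and $\alpha_\tau$ for the corresponding coupling and $1$-form, and we put
\[
 \Psi(\tau):=\Phi(c_\tau)-\frac n2\log(4\pi\tau).
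\]

\begin{proposition}\label{prop:ODE}
Let $\tau>0$, and let $a\in\R$ satisfy $\int|\alpha_s|^2dm\ge a$ for all $0<s\le\tau$. Then
\[
 \Psi(\tau)\ge-\frac\tau3\Big(\int P_F\,dm+\eta-a\Big).
\]
In particular, $\Psi(\tau)\ge-(K+\eta)\tau/3$ for all $\tau>0$.
\end{proposition}

\begin{proof}
The function $\Phi(c_s)$ is a supremum of affine functions of $1/s$, so it is locally Lipschitz in $s$. Where it is differentiable, its derivative is that of the affine function attaining the supremum. Thus $s\frac d{ds}\Phi(c_s)=\int c_s\,d\pi_s$ for almost all $s$. Moreover, $s|d_xc_s|^2\le c_s$.

Put $E:=\int P_F\,dm+\eta-a$. Then \eqref{eq:av2}, with $s$ in place of $\tau$, gives
\[
 \Phi(c_s)+2s\frac d{ds}\Phi(c_s)\ge n+\frac n2\log(4\pi s)-sE .
\]
This says that $\Psi+2s\Psi'\ge-sE$, or equivalently $(\sqrt s\,\Psi)'\ge-\frac12\sqrt s\,E$. By \eqref{eq:blocks} with $r=\sqrt s$, the function $\Psi$ is bounded below near $0$. Integration from $0$ to $\tau$ proves the claim.
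\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By scaling we may assume that $\varrho=1$. Choose $o\in\SSS^n$ such that $f=o$ outside a compact set. The open set $X_0:=X\setminus f^{-1}(o)$ is again an oriented Riemannian pseudomanifold, for a suitable locally finite triangulation. Let $\mathsf s\colon\SSS^n\setminus\{o\}\to\R^n$ be the stereographic projection, which has conformal factor $(1+|\mathsf s|^2)/2$.

The map $F:=n\,\mathsf s\circ f\colon X_0\to\R^n$ is proper and has non-zero degree. It satisfies $|dF|_1\le(n^2+|F|^2)/2$, that is, $P_F\le n^2$. So we are in Setup \ref{setup:coupling} for $X_0$, with $K=n^2$ and with $D$ the restriction of $d$.

By \eqref{eq:Gibbs} and Proposition \ref{prop:ODE},
\[
 \log\sup_y\G(y,\tau)\ge\Psi(\tau)\ge-(n^2+\eta)\tau/3 .
\]
Letting $A\to\infty$ and using \eqref{eq:cutoff}, we obtain part \ref{main:a}.

For part \ref{main:b}, fix $\lambda>1$ and choose $A$ so large that $\int|F|\,dm+\sqrt\eta\le\lambda n$. For $\beta,r>0$ let
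\[
 c_{\beta,r}:=\beta\,(d-r)_+,\qquad\Phi_\beta(r):=\Phi(c_{\beta,r}),
\]
and let $\pi_{\beta,r}$ be the optimal coupling. The function $\Phi_\beta$ is Lipschitz and non-decreasing in $r$. As $\beta\to\infty$ it decreases to a function $\Phi_\infty$, which is finite by \eqref{eq:blocks}.

We use $\pi_{\beta,r}$ as a competitor for $\Phi_\beta(r+s)$ with $s\downarrow0$, and for $\Phi_{\beta/2}(r)$. This gives
\[
 \Phi_\beta'(r)\ge\beta\,\pi_{\beta,r}\{d>r\}\ge\int|d_xc_{\beta,r}|\,d\pi_{\beta,r}
\]
for almost all $r$, and
\[
 0\le\eps_\beta(r):=\int c_{\beta,r}\,d\pi_{\beta,r}\le2\big(\Phi_{\beta/2}(r)-\Phi_\beta(r)\big)\xrightarrow{\ \beta\to\infty\ }0
\]
for all $r$. Hence \eqref{eq:av1} yields
\[
 2\Phi_\beta'\ge n\,\omega_n^{1/n}e^{-(\Phi_\beta+\eps_\beta)/n}-\lambda n .
\]
We integrate over compact intervals in $(0,\infty)$ and let $\beta\to\infty$, using Fatou's lemma. It follows that the non-decreasing positive function $v:=e^{\Phi_\infty/n}$ satisfies $2v'\ge\omega_n^{1/n}-\lambda v$ almost everywhere. The function $e^{\lambda r/2}v(r)$ is also non-decreasing, so it is at least the integral of its derivative. Therefore
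\[
 v(r)\ge\omega_n^{1/n}\lambda^{-1}\big(1-e^{-\lambda r/2}\big).
\]

On the other hand, \eqref{eq:Gibbs} and monotone convergence show that $v(r)^n\le\sup_y\vol\{d(\cdot,y)\le r\}$. Letting $\lambda\downarrow1$ and $r\uparrow R$ proves part \ref{main:b}. \qed

\begin{remark}\label{rem:two}
The factor $2$ in part \ref{main:b} is the factor $2$ in \eqref{eq:av1}. Keeping the marginals fixed forces us to subtract the mean $\alpha$ in \eqref{eq:score}. This can double an $L^1$-norm, whereas it decreases an $L^2$-norm. For this reason there is no such loss in part \ref{main:a}.
\end{remark}

\subsection{Proofs of Corollaries \ref{cor:Geroch} and \ref{cor:systole}}

Let $\widehat M$ be a connected cover of $M$, and let $\tilde y\in\widetilde M$ lie over $\hat y\in\widehat M$. The covering map sends $B(\tilde y,r)$ onto $B(\hat y,r)$. Hence $\vol B(\tilde y,r)\ge\vol B(\hat y,r)$ for all $r$, and so $\G(\tilde y,\tau)\ge\G(\hat y,\tau)$. Corollary \ref{cor:Geroch} now follows from Theorem \ref{thm:main} by letting $\varrho\to\infty$. The maximum is attained because $\G(\cdot,\tau)$ is continuous and invariant under deck transformations.

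Open balls of radius $\sys(M)/2$ in $\widetilde M$ project injectively to $M$. Hence $\vol(M)\ge\omega_n(\sys(M)/4)^n$. Finally, $\omega_n^{1/n}\ge2/\sqrt n$, since the unit ball contains a cube of this side length. This proves Corollary \ref{cor:systole}. \qed

\section{Llarull's inequality on singular spaces}\label{sec:Llarull}

\subsection{A cone with a cylindrical end}

Let $(M,g)$, $f$ and $\kappa$ be as in Theorem \ref{thm:metricLlarull}, and suppose that $\kappa>n(n-1)$. Choose $\mu>0$ with $\kappa':=n(n-1)+3\mu<\kappa$, and let $M'$ be the round $n$-sphere of scalar curvature $\kappa'$. By \eqref{eq:expansion} there is $r_1>0$ such that
\begin{equation}\label{eq:comparison}
 \vol B(y,r)\le\vol B(y',r)\qquad\text{for all }y\in M,\ y'\in M'\text{ and }r\le r_1 .
\end{equation}

As in \cite{CHSS}, we pass to a conical space of dimension $N:=n+1$. We use the margin $\mu$ to open its tip into a thin cylinder.

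Choose $0<b_1\le1$ with $(2N+3)b_1^2\le\mu$. Let $\lambda\colon\R\to[0,1]$ be smooth, equal to $0$ near $-\infty$ and to $1$ on $[\log b_1,\infty)$, with $0\le\lambda'\le\mu/2n$. Let $b$ solve $b'=\lambda(\log b)$ with $b(0)=b_1$. Then $b$ is defined on all of $\R$, and
\[
 \inf b>0,\qquad0\le b'\le1,\qquad0\le2n\,bb''\le\mu,\qquad b'=1\ \text{ on }[0,\infty).
\]

\begin{setup}\label{setup:cone}
Let
\begin{enumerate}[label=$\triangleright$]
\item $X:=\R\times M$ with the metric $dt^2+b(t)^2g$. We write its points as $x=(t_x,\bar x)$;
\item $F(x):=b(t_x)f(\bar x)+(-t_x)_+\,o\in\R^N$, where $o\in\SSS^n\subset\R^N$ is a fixed point;
\item $D(x,y):=D_0(t_x,t_y,d(\bar x,\bar y))$, where $D_0(t,s,\theta)$ is the distance from $(t,\theta)$ to $(s,0)$ in the plane $(\R^2,dt^2+b(t)^2d\theta^2)$.
\end{enumerate}
\end{setup}

The map $F$ is proper. For $R>b_1$, the preimage of $-Ro$ is $\{b(t)=R\}\times f^{-1}(-o)$, and $F=bf$ near this set. Hence $\deg F=\pm\deg f\ne0$. Since $|d(bf)|_1\le b'+n\le N$, we have almost everywhere
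\begin{equation}\label{eq:Pcone}
 P_F\le2N-b^2\quad\text{on }\{t>0\},\qquad P_F\le2N+2\quad\text{on }\{t\le0\}.
\end{equation}

The plane in Setup \ref{setup:cone} is complete with curvature $-b''/b\le0$, so $D_0^2$ is smooth. The chain rule shows that $|d_xD|\le1$ almost everywhere. Thus we are in Setup \ref{setup:coupling}, in dimension $N$ and with $K=2N+2$. We keep $A$ fixed until the last step of the proof.

Let $X':=\R\times M'$ carry the smooth warped product metric with the same function $b$. Its distance is given by the same formula as $D$. We denote its Laplacian by $\Delta'$. Its scalar curvature is
\begin{equation}\label{eq:scalcone}
 \scal'=\frac{\kappa'-n(n-1)b'^2-2n\,bb''}{b^2}\ge\frac{2\mu}{b^2}.
\end{equation}
Let $\Theta$ be a primitive of $b$, and put
\[
 Q:=2\Delta'\Theta-|d\Theta|^2=2Nb'-b^2 .
\]
We regard functions of $t$ as functions on $X$. By \eqref{eq:Pcone} we have $Q-P_F\ge0$ for $t>0$, and $Q-P_F\ge-(2N+3)\ge-\mu/b^2$ for $t\le0$. Together with \eqref{eq:scalcone}, this gives
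\begin{equation}\label{eq:positive}
 \scal'+Q-P_F\ge\mu/b^2\qquad\text{a.e.\ on }X .
\end{equation}

\subsection{Couplings at small scales}

\begin{lemma}\label{lem:Laplace}
Let $k$ be a smooth positive function of $t$. As $\tau\to0$ we have, uniformly for $y\in S$,
\[
 (4\pi\tau)^{-N/2}\int_Se^{-c_\tau(x,y)}k(t_x)\,d\!\vol(x)\le k(t_y)+\tau\Big(\Delta'k-\frac13\scal'k\Big)(t_y)+o(\tau).
\]
\end{lemma}

\begin{proof}
Choose a compact interval $I$ whose interior contains $t_x$ for all $x\in S$. Contracting the coordinate $\theta$ shortens curves in the plane. So, for fixed $t\in I$, the function $G(\theta):=\exp(-D_0(t,t_y,\theta)^2/4\tau)$ is non-increasing on $[0,\infty)$. Applying \eqref{eq:comparison} to the level sets of $(G-G(r_1))_+$, we obtain
\[
 \int_MG(d(\cdot,\bar y))\le\int_{M'}G(d(\cdot,y'))+G(r_1)\vol(M).
\]
The last term is exponentially small in $1/\tau$, because $D_0(t,s,r_1)\ge r_1\inf b$.

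We multiply by $k(t)b(t)^n$ and integrate over $I$. This bounds the integral in the lemma by the corresponding integral over $I\times M'\subset X'$, up to an exponentially small error. On the smooth manifold $X'$, the stated expansion follows from Taylor's formula in normal coordinates, in which the volume density is $1-\frac16\mathrm{Ric}(z,z)+O(|z|^3)$.
\end{proof}

\begin{lemma}\label{lem:moments}
For every continuous function $\gamma$ on $S\times S$,
\[
 \lim_{\tau\to0}\int\gamma\,c_\tau\,d\pi_\tau=\frac N2\int\gamma(y,y)\,dm(y).
\]
\end{lemma}

\begin{proof}
Let $\eps\in\R$ satisfy $|\eps\gamma|\le1/2$. We use $\pi_\tau$ as a competitor for $\Phi((1-\eps\gamma)c_\tau)$. By \eqref{eq:Gibbs},
\[
 \Psi(\tau)+\eps\int\gamma\,c_\tau\,d\pi_\tau\le\int\log\Big((4\pi\tau)^{-N/2}\int_Se^{-(1-\eps\gamma)c_\tau}\,d\!\vol(x)\Big)dm(y).
\]
By Proposition \ref{prop:ODE} we have $\liminf_{\tau\to0}\Psi(\tau)\ge0$.

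Let $0<\eps'<1/4$. On a neighbourhood of the diagonal we have $1-\eps\gamma(x,y)\ge1-\eps\gamma(y,y)-\eps'$. The complement of this neighbourhood contributes an exponentially small amount to the inner integral. We apply Lemma \ref{lem:Laplace} with $k=1$ and with $\tau/(1-\eps\gamma(y,y)-\eps')$ in place of $\tau$. Letting $\tau\to0$ and then $\eps'\to0$, we find
\[
 \limsup_{\tau\to0}\ \eps\int\gamma\,c_\tau\,d\pi_\tau\le-\frac N2\int\log\big(1-\eps\gamma(y,y)\big)\,dm(y).
\]
Now divide by $\eps$, and let $\eps$ tend to $0$ from either side.
\end{proof}

The next lemma recovers the term that we discarded in the proof of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:drift}
We have $\displaystyle\liminf_{\tau\to0}\int|\alpha_\tau|^2\,dm\ge\frac14\int Q\,dm$.
\end{lemma}

\begin{proof}
Let $\xi:=b\,\partial_t$. In the plane $(\R^2,dt^2+b^2d\theta^2)$, this is the gradient of $\Theta$, and the Hessian of $\Theta$ is $b'$ times the metric. Taylor expansion of $\Theta$ along geodesics in this plane gives, on $S\times S$,
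\[
 d_x(D^2)(\xi)=2\big(\Theta(t_x)-\Theta(t_y)\big)+b'(t_y)D^2+O(D^3).
\]
The first term integrates to zero against $\pi_\tau$, since the two marginals agree. By \eqref{eq:score} and Lemma \ref{lem:moments}, applied to $\gamma=b'(t_y)$ and to $\gamma=D$,
\[
 \int\alpha_\tau(\xi)\,dm=\int\big(b'(t_y)+O(D)\big)\,c_\tau\,d\pi_\tau\ \longrightarrow\ \frac N2\int b'\,dm .
\]
The claim follows from $|\alpha_\tau|^2\ge\alpha_\tau(\xi)-b^2/4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:metricLlarull}}

By Proposition \ref{prop:ODE} and Lemma \ref{lem:drift},
\begin{equation}\label{eq:lower}
 \liminf_{\tau\to0}\frac{\Psi(\tau)}\tau\ge-\frac13\int\Big(P_F-\frac Q4\Big)dm-\frac\eta3 .
\end{equation}

Adding $(\Theta(t_x)-\Theta(t_y))/2$ to $c_\tau$ does not change $\Phi(c_\tau)$, again because the marginals agree. We apply \eqref{eq:Gibbs} to this modified function and use Lemma \ref{lem:Laplace} with $k=e^{-\Theta/2}$. Since $\Delta'k=-Qk/4$, we obtain
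\begin{equation}\label{eq:upper}
 \limsup_{\tau\to0}\frac{\Psi(\tau)}\tau\le-\int\Big(\frac Q4+\frac{\scal'}3\Big)dm .
\end{equation}

Inequalities \eqref{eq:lower} and \eqref{eq:upper} give $\int(\scal'+Q-P_F)\,dm\le\eta$. By \eqref{eq:positive}, this implies
\[
 \mu\int b^{-2}\psi_A^2\,w\le\eta .
\]
Finally we let $A\to\infty$. By \eqref{eq:cutoff} and Fatou's lemma, $\int b^{-2}w\le0$. This is impossible, since $w$ is a probability density. Hence $\kappa\le n(n-1)$. \qed

\appendix

\section{Piecewise affine interpolation}\label{app}

Let $X$ be connected and non-compact, and let $\Omega$ and $p>n$ be as in Setup \ref{setup:discrete}. We order the vertices of $\Omega$ and use its $l$-fold edgewise subdivision \cite{EG}. The simplices of this subdivision have diameter $O(1/l)$. Up to translation and scaling they have finitely many shapes, independently of $l$. For a continuous map $\zeta$ on $\Omega$, let $I_l\zeta$ be the map which is affine on each of these simplices and agrees with $\zeta$ at the vertices.

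We write $W^{1,p}(\Omega)$ for the space of continuous maps which are of class $W^{1,p}$ on each $n$-simplex. In the following lemma, the Riemannian metric may be replaced by a Euclidean metric on each of the finitely many original simplices.

\begin{lemma}\label{lem:app}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{app:Morrey} Bounded subsets of $W^{1,p}(\Omega)$ are uniformly bounded and equicontinuous. If $v\in W^{1,p}(\Omega)$ vanishes on $\partial\Omega$, then $\|v\|_\infty\le C\|dv\|_p$.
\item\label{app:linear} If $\zeta$ is Lipschitz, then $\|dI_l\zeta\|_\infty$ is bounded, and $I_l\zeta\to\zeta$ uniformly and in $W^{1,p}$.
\item\label{app:nonlinear} Let $\varphi$ be a Lipschitz function and let $T\colon\R^n\to\R^n$ be smooth. Let $u_l=I_lu_l$ be a bounded sequence in $W^{1,p}(\Omega)$. Then $I_l(\varphi T(u_l))-\varphi T(u_l)\to0$ in $W^{1,p}$.
\end{enumerate}
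\end{lemma}

\begin{proof}
Part \ref{app:Morrey} is Morrey's inequality on each simplex. For its second assertion, note that every component of $\Omega$ meets $\partial\Omega$.

By Morrey's inequality on the small simplices and by scaling, the operators $I_l$ are bounded on $W^{1,p}$ and on $W^{1,\infty}$ of each original simplex, uniformly in $l$. On such a simplex, $I_l\zeta\to\zeta$ in $W^{1,p}$ for smooth $\zeta$. Since smooth maps are dense, \ref{app:linear} follows.

For \ref{app:nonlinear} put $z_l:=(I_l\varphi,u_l)$ and $\Gamma(a,z):=aT(z)$. Then $I_l(\varphi T(u_l))=I_l\Gamma(z_l)$, and $\Gamma(z_l)-\varphi T(u_l)\to0$ in $W^{1,p}$ by \ref{app:linear}. On a small simplex $\Delta$ the map $z_l$ is affine, so the second derivatives of $\Gamma(z_l)$ are bounded by $C|dz_l|^2$. Hence, on $\Delta$,
\[
 \big|d\big(I_l\Gamma(z_l)-\Gamma(z_l)\big)\big|\le C\operatorname{diam}(\Delta)\,|dz_l|^2\le C'\operatorname{osc}_\Delta(z_l)\,|dz_l| ,
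\]
and $|I_l\Gamma(z_l)-\Gamma(z_l)|\le C\operatorname{osc}_\Delta(z_l)$. By \ref{app:Morrey}, these oscillations tend to zero uniformly. Since $\|dz_l\|_p$ is bounded, the claim follows.
\end{proof}

\end{document}
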